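# Blow-up rates for the critical gKdV equation near the soliton: a gap and a stable 2/5 law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider all $H^1$ solutions of the quintic gKdV equation with mass close to that of the soliton, with no decay assumption. If such a solution blows up at a finite time $T$, it splits into one soliton and a remainder that converges in $L^2$. Moreover, either $\|u_x\|_{L^2}\sim C(T-t)^{-2/5}$, or $(T-t)^{3/7}\|u_x\|_{L^2}\to\infty$. With known constructions, this shows that the set of blow-up exponents is exactly $\{2/5\}\cup(3/7,\infty)$. The $2/5$ law is stable in $H^1$, whereas finite-time blow-up at spatial infinity occurs only for a meagre set of data. Generic data of negative energy blow up in finite time at a finite point.

## 1. Introduction

Consider
$$u_t+(u_{xx}+u^5)_x=0,\qquad u(0)=u_0\in H^1(\mathbb R),\tag{1.1}$$
on its maximal interval $[0,T)$. Write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and scalar product of $L^2$. The mass $\|u\|^2$ and the energy $E(u)=\frac12\int u_x^2-\frac16\int u^6$ are conserved. The ground state $Q=(3\operatorname{sech}^2 2x)^{1/4}$ solves $Q''+Q^5=Q$, and solutions with $\|u_0\|<\|Q\|$ are global [We]. We work in
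$$\mathcal B=\{u_0\in H^1:\ \|u_0\|^2<\|Q\|^2+\kappa\},$$
where $\kappa>0$ is a small universal constant. A solution with $T<\infty$ has *exponent* $\nu$ if $(T-t)^\nu\|u_x(t)\|$ has a finite positive limit.

### Previous results

- Merle [Me] proved that negative-energy data in $\mathcal B$ blow up in finite or infinite time. Martel and Merle [MM3] obtained finite time under a decay assumption.
- Martel and Merle [MM2] proved that blow-up solutions in $\mathcal B$ converge weakly to $\pm Q$ after rescaling, and they excluded the self-similar exponent $1/3$. No exponent above $1/3$ had been excluded.
- Martel, Merle and Raphaël [MMR1] classified the data $Q+\varepsilon_0$ with $\varepsilon_0$ small in $H^1$ and $\int_{x>0}x^{10}\varepsilon_0^2<1$. In this class blow-up has exponent $1$, occurs at $x=+\infty$, and is stable relative to the class. The class has empty interior in $H^1$.
- Solutions with mass arbitrarily close to that of $Q$ have been constructed for $\nu>11/13$ [MMR3], $\nu\in(1/2,1)$ [Ma1], $\nu=1/2$ [Ma2], $\nu\in(3/7,1/2)$ [MP2] and $\nu=2/5$ [MP1]. The last two constructions use compactness and give no stability.

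Martel and Pilod conjectured in [MP1] that every exponent in $(1/3,1/2)$ occurs. In [MP2, §1.3] they asked instead whether $2/5$ and $\nu>3/7$ are the only exponents (Problem 3). They also asked whether finite-point blow-up always leaves a residue in $H^1$ (Problem 1).

### New results

**Theorem 1 (dichotomy).** *Let $u_0\in\mathcal B$ and $T<\infty$. After replacing $u$ by $-u$ if necessary, there are $u^*\in L^2$ and $C^1$ functions $\lambda>0$ and $\sigma$ such that, as $t\uparrow T$,*
$$u(t)-\lambda^{-1/2}Q\Big(\frac{\cdot-\sigma}{\lambda}\Big)\to u^*\ \text{ in }L^2,\qquad \lambda\|u_x\|\to\|Q'\|,\qquad \sigma\uparrow\sigma^*\in(-\infty,+\infty].$$
*Exactly one of the following holds.*

**(I)** *$\sigma^*<\infty$, $u^*\in H^1(\sigma^*,\infty)$, the limit $r_*=u^*(\sigma^*+)$ is negative, and*
$$\lambda(t)\sim\Big(\frac{10\,|r_*|}{\|Q\|_{L^1}}\,(T-t)\Big)^{2/5}.$$
*The residue $u^*$ is discontinuous at $\sigma^*$, so $u^*\notin H^1(\mathbb R)$.*

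**(II)** *$\lambda(t)=o\big((T-t)^{3/7}\big)$ and $u^*\in H^1(\mathbb R)$. If $\sigma^*<\infty$, then $u^*(\sigma^*)=0$.*

In particular $\|u_x(t)\|\ge c(u_0)(T-t)^{-2/5}$ near $T$, and this bound is sharp. The constructions listed above give the following consequence.

**Corollary.** *The set of exponents of solutions with data in $\mathcal B$ is exactly $\{2/5\}\cup(3/7,\infty)$.*

Thus, in $\mathcal B$, the conjecture of [MP1] is false and Problem 3 of [MP2] has a positive answer. Problem 1 has a negative answer.

**Theorem 2 (stability).** *The set $\mathcal O$ of data in $\mathcal B$ that lead to (I) is open in $H^1$, and $Q$ lies in its closure.*

So the $2/5$ law occurs for some $C_c^\infty$ data. To my knowledge, no $H^1$-open set of data blowing up in finite time was previously known for (1.1).

**Theorem 3 (generic data).** *There is a dense $G_\delta$ set $\mathcal R\subset H^1$ such that, for $u_0\in\mathcal R\cap\mathcal B$:*

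*(a) if $T<\infty$, then $\sigma^*<\infty$;*

*(b) if $E(u_0)<0$, then $T<\infty$.*

Since $\sigma_t$ is comparable to $\lambda^{-2}$, the data with an exponent $\nu\ge1/2$ form a meagre set. This includes the exponent $1$ of [MMR1]. I do not prove that $\mathcal O$ is dense among blow-up data.

### Method

The constructions in [MMR3, Ma1, Ma2, MP1, MP2] rest on a formal law for a soliton moving over a prescribed background $f$:
$$d\sqrt\lambda/d\sigma\approx 2f(\sigma)/\|Q\|_{L^1}.$$
Case (I) corresponds to $\sqrt\lambda$ reaching zero transversally.

To treat arbitrary solutions, we make the height of the background a fourth modulation parameter $\rho$ and measure the remainder only in $\dot H^1$. We construct a functional $\mathcal G$ controlling this remainder such that $(\rho^3-\mathcal G)/\lambda^2$ is nondecreasing. Case (I) occurs exactly when this quantity becomes positive.

The use of a persistent sign condition follows Raphaël's gap theorem for NLS [Ra]. The weighted estimates descend from Kato [Ka] and [MMR1]. Transforming the linearized equation to obtain a signed virial identity is an idea of Martel [Mar]; we use a different, explicit transformation. Section 7 uses the $L^1$-type functional of [MM1].

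## 2. A decomposition with four parameters

Let $L=-\partial_y^2+1-5Q^4$, $\Lambda=\frac12+y\partial_y$ and $m=\frac14\int Q$. Then
$$LQ'=0,\qquad L\Lambda Q=-2Q,\qquad(\Lambda Q,Q)=0,\qquad\int\Lambda Q=-2m.$$
Let $\mathcal T_\delta$ be the open set of $u\in H^1$ such that $\|\lambda^{1/2}u(\lambda\cdot+\sigma)-Q\|_{H^1}<\delta$ for some $\lambda>0$ and $\sigma\in\mathbb R$. We use three known facts.

**(F1)** [KPV] Equation (1.1) is locally well posed in $H^1$. Solutions depend continuously on the data on compact subintervals of $[0,T)$, and $H^k$ regularity persists. If $T<\infty$, then $\|u_x(t)\|\to\infty$.

**(F2)** (Variational characterization of $Q$; see [We, Me, Ra].) For every $\delta>0$ there is $\kappa>0$ such that any $u\ne0$ with $\|u\|^2\le\|Q\|^2+\kappa$ and $E(u)\le\kappa\|u_x\|^2$ lies in $\mathcal T_\delta\cup(-\mathcal T_\delta)$.

**(F3)** ([MMR1, MMR3]; see [Ma2, Lemma 3.1].) There are smooth bounded functions $P,S$ with
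$$(LP)'=\Lambda Q,\quad LS=1,\quad P(-\infty)=2m,\quad P(+\infty)=0,\quad (P,Q)=m^2,\quad (S,Q)=m.$$
The functions $P'$, $S-1$ and all their derivatives are $O(e^{-a|y|})$ for every $a<1$.

**Weights.** Fix the following smooth functions:

- $\zeta\ge0$, supported in $(0,1)$, with $\int\zeta=1$;
- $\varphi>0$, equal to $e^{y/4}$ for $y\le0$ and to $e^{-y/2}$ for $y\ge1$;
- $\psi(y)=\int_{-\infty}^y\operatorname{sech}(z/2)\,dz$, which satisfies $|\psi''|\le\frac12\psi'$ and $|\psi'''|\le\frac14\psi'$.

A subscript denotes translation, as in $\zeta_A=\zeta(\cdot-A)$.

**Constants.** Let $A$ be large and put $\theta=e^{-A/12}$. Until $A$ is fixed in Proposition 4.4, the constants in $c$, $C$, $O(\cdot)$, $\lesssim$ and $\approx$ are independent of $A$ and $\delta$, while $C_A$ may depend on $A$. We take $\delta$ small depending on $A$, so that $C_A\delta$ is smaller than any required power of $\theta$.

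For $u\in\mathcal T_\delta$, write
$$v(y)=\lambda^{1/2}u(\lambda y+\sigma)=Q+w,\qquad w=V+\varepsilon,\qquad V=bP+rS,$$
where $(\lambda,\sigma,b,r)$ are chosen so that
$$(\varepsilon,\Lambda Q)=(\varepsilon,Q')=(\varepsilon,Q)=(\varepsilon,\zeta_A)=0.\tag{2.1}$$
At $u=Q$, the derivatives of $\varepsilon$ in the four parameters are $\Lambda Q,Q',-P,-S$. As $A\to\infty$, their pairings with the four test functions tend to a triangular matrix with diagonal $\|\Lambda Q\|^2,\|Q'\|^2,-m^2,-1$. The implicit function theorem therefore gives parameters that are continuous on $\mathcal T_\delta$ and $C^1$ in time along solutions. With $p=|b|+|r|$,
$$\|w\|_{H^1}+p+\|\varepsilon\|_\infty+\|\varepsilon_y\|\lesssim\delta .$$
There is no cutoff in $V$, so in general $\varepsilon\notin L^2$. Set
$$\rho=-r/m,\qquad n^2=\int e^{-|y|/2}(\varepsilon^2+\varepsilon_y^2),\qquad d^2=\int_A^{A+1}\varepsilon_y^2,$$
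$$\mathcal N=\int\varphi_A(\varepsilon^2+\varepsilon_y^2+\varepsilon_{yy}^2),\qquad \mathcal S=\int\psi_A'(\varepsilon_y^2+\varepsilon_{yy}^2).$$
Computations involving $\varepsilon_{yy}$ are made for $H^\infty$ solutions. This restriction is removed in Proposition 4.4.

Comparing weights gives
$$n^2+\int e^{-|y|/2}\varepsilon_{yy}^2\lesssim\theta^{-3}\mathcal N,\qquad d^2\lesssim\mathcal S\lesssim\mathcal N,\qquad d\le C_An.\tag{2.2}$$
By (2.1), $\varepsilon$ vanishes somewhere in $[A,A+1]$. Cauchy–Schwarz and Hardy's inequality with an exponential weight give
$$\sup_{[A,A+1]}|\varepsilon|\le d,\qquad|\varepsilon(y)|\le C_A\langle y\rangle^{1/2}\|\varepsilon_y\|,\qquad\int\psi_A'\varepsilon^2\lesssim\mathcal S.\tag{2.3}$$
In particular $n\le C_A\|\varepsilon_y\|$.

**Lemma 2.1.** *With $E=E(u)$, we have $\lambda^2|E|\lesssim\delta$ and*
$$\|w\|_\infty^2\le C_A\delta\|\varepsilon_y\|,\tag{2.4}$$
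$$m^2(b-\rho)=(w,Q)=-\lambda^2E+E(w)+O(p^2+n^2),\qquad0\le E(w)\lesssim p^2+\|\varepsilon_y\|^2.\tag{2.5}$$

*Proof.* The limits of $V$ at $\pm\infty$ are $r$ and $r+2mb$. Hence, for $\ell$ larger than a universal constant,
$$p\lesssim\ell^{-1/2}\|V\|_{L^2(-\ell,\ell)}\lesssim\ell^{-1/2}\delta+C_A\ell^{1/2}\|\varepsilon_y\|.$$
Averaging over intervals of length $\ell$ gives $\|w\|_\infty\le\ell^{-1/2}\|w\|+\ell^{1/2}\|\varepsilon_y\|+\|V_y\|_{L^1}$, and $\|V_y\|_{L^1}\lesssim p$. Taking $\ell=C\delta/\|\varepsilon_y\|$ proves (2.4).

For the other claims, expand $\lambda^2E=E(Q+w)$ using $E(Q)=0$ and $Q''+Q^5=Q$. The sign of $E(w)$ follows from the Gagliardo–Nirenberg inequality, since $\|w\|$ is small. ∎

Along a solution in $\mathcal T_\delta$, put
$$ds=\lambda^{-3}dt,\qquad\alpha=\lambda_s/\lambda,\qquad\beta=\sigma_s/\lambda-1,\qquad N=v^5-Q^5-5Q^4w.$$
Then
$$v_s=-(v_{yy}+v^5)_y+(1+\beta)v_y+\alpha\Lambda v,\tag{2.6}$$
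and by (F3),
$$\varepsilon_s=(L\varepsilon)_y+(\alpha+b)\Lambda Q+\beta Q'+g,\qquad g=-b_sP-r_sS+\alpha\Lambda w+\beta w_y-N_y.\tag{2.7}$$

**Lemma 2.2.** *Let $\mu=|\alpha+b|+|\beta|+|b_s|+|r_s|$. Then*
$$\mu\lesssim n+d+p^2\lesssim\delta,\qquad\mu^2+\alpha^4\lesssim\theta^{-3}\mathcal N+p^4,\tag{2.8}$$
$$\big|r_s-\tfrac\alpha2r\big|^2\lesssim\mathcal S+\theta^9(\mathcal N+p^4),\qquad b_s^2+r_s^2\lesssim\mathcal S+p^4+\theta^9\mathcal N.\tag{2.9}$$

*Proof.* Pair (2.7) with the test functions in (2.1). For the first three, $(L\varepsilon)_y$ contributes $O(n)$, and $\alpha\Lambda w+\beta w_y-N_y$ contributes $O((\mu+p+n)(p+n))$. For the fourth,
$$|((L\varepsilon)_y,\zeta_A)|\lesssim d,\qquad\big|(\Lambda w,\zeta_A)-\tfrac r2\big|+|(w_y,\zeta_A)|\lesssim\theta^6p+Ad,\qquad|(N_y,\zeta_A)|\lesssim\theta^6(p^2+d^2).$$
Inverting the matrix described after (2.1) gives (2.8).

Since $\Lambda Q,Q',P,S-1$ are $O(\theta^6)$ on $[A,A+1]$, the fourth equation now gives
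$$\big|r_s-\tfrac\alpha2r\big|\lesssim d+\theta^6(\mu+p^2).$$
In the third equation, $((L\varepsilon)_y,Q)=-(\varepsilon,LQ')=0$. Hence $|m^2b_s+mr_s|\lesssim p^2+\delta(n+d)$. With (2.2), these two bounds give (2.9). ∎

## 3. A conjugation identity

Let $\tau=\tanh2y$, so that $Q'=-\tau Q$, $\tau'=2(1-\tau^2)$ and $Q^4=3(1-\tau^2)$. Let $f$ be smooth, with $f$ and its derivatives of at most polynomial growth, and suppose $(f,Q)=0$. Define
$$h=Q^{-2}\int_{-\infty}^yQf=-Q^{-2}\int_y^\infty Qf,\qquad Kf=Qh,\qquad\mathbf Df=Qh''.$$
Then $f=Qh'+2Q'h$, and differentiation gives
$$(Kf)'=f+\tau Kf,\qquad\mathbf Df=f'+3\tau f+4Kf.\tag{3.1}$$
Write $\|f\|_\varphi^2=\int\varphi_Af^2$.

**Lemma 3.1.** *We have $\mathbf D\Lambda Q=\mathbf DQ'=0$, $\|Kf\|_\varphi\lesssim\|f\|_\varphi$, and*
$$\mathbf D\big((Lf)'\big)=\Big(-\partial_y^3+(1+Q^4)\partial_y+\tfrac12(Q^4)'\Big)\mathbf Df.\tag{3.2}$$
*If also $(f,\Lambda Q)=(f,Q')=0$, then, uniformly in $A$,*
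$$\|f\|_\varphi+\|f'\|_\varphi+\|f''\|_\varphi\approx\|\mathbf Df\|_\varphi+\|(\mathbf Df)'\|_\varphi.\tag{3.3}$$

*Proof.* The functions $\Lambda Q$ and $Q'$ correspond to $h=y/2$ and $h=1/2$, so $\mathbf D$ annihilates them.

From $LQ=-4Q^5$ and $LQ'=0$ we get
$$Lf=-Qh'''-4Q'h''-4Qh',\qquad Q(Lf)'=(QLf+Q'f'-Q''f)'.$$
Since $3Q'^2-QQ''=2Q^2$, we also have $Q'f'-Q''f=QQ'h''+2Q^2h'$. The function $h$ associated with $(Lf)'$ is therefore $-h'''+3\tau h''-2h'$. As $Q\,\partial\,Q^{-1}=\partial+\tau$,
$$\mathbf D\big((Lf)'\big)=\big[-(\partial+\tau)^3+3(\partial+\tau)^2\tau-2(\partial+\tau)\big]\mathbf Df.$$
The bracket expands to $-\partial^3+(4-3\tau^2)\partial-6\tau(1-\tau^2)$. This is (3.2).

Since $\varphi_A(y)\lesssim e^{|y-z|/2}\varphi_A(z)$, every kernel that is $O(e^{-|y-z|/2})$ acts boundedly for $\|\cdot\|_\varphi$, uniformly in $A$. This applies to $K$: use the first formula for $h$ when $y<0$ and the second when $y>0$. With (3.1), it gives $\gtrsim$ in (3.3).

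For the converse, integrate $h''=\mathbf Df/Q$ twice from $0$:
$$f=2h(0)Q'+2h'(0)\Lambda Q+\tilde f,\qquad\tilde f(y)=\int_0^y\frac{Q(y)+2(y-z)Q'(y)}{Q(z)}\,\mathbf Df(z)\,dz.$$
This kernel is $O(e^{-|y-z|/2})$. So is the kernel of the orthogonal projection $\Pi$ onto $\operatorname{span}(Q',\Lambda Q)$. As $f=\tilde f-\Pi\tilde f$, we get $\|f\|_\varphi\lesssim\|\mathbf Df\|_\varphi$. The bounds on $f'$ and $f''$ follow from (3.1). ∎

## 4. The monotonicity formula

For a function $X(s)$, write
$$\nabla_sX=X_s-2\alpha X=\lambda^2\frac d{ds}\frac X{\lambda^2}.$$

**Lemma 4.1 (interior estimate).** *The quantity $\mathcal I=\int\varphi_A(\mathbf D\varepsilon)^2$ satisfies $0\le\mathcal I\le C_A\|\varepsilon_y\|^2$ and*
$$\nabla_s\mathcal I+c\,\mathcal N\le C(\mathcal S+p^4).$$

*Proof.* The first claim follows from (3.1) and (2.3). Let $q=\mathbf D\varepsilon$. Equation (2.7) shows that $(g,Q)=0$, so we may apply $\mathbf D$ to it. By (3.2),
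$$\mathcal I_s=-3\int\varphi_A'q_y^2-\int\big((1+Q^4)\varphi_A'-\varphi_A'''\big)q^2+2\int\varphi_Aq\,\mathbf Dg.$$
For $y\le A$ we have $\varphi_A'=\varphi_A/4$ and $\varphi_A'''=\varphi_A/64$, so the first two terms are coercive there.

For $y>A$, the weight $\varphi_A$ and its derivatives are $O(\psi_A')$, and $K\varepsilon(y)$ depends only on $\varepsilon|_{(A,\infty)}$. Thus (3.1) and (2.3) give $\int_{y>A}\varphi_A(q^2+q_y^2)\lesssim\mathcal S$.

In the last term, use (3.1) and integrate $g_y$ by parts. By (3.3),
$$\mathcal I_s+c\,\mathcal N\le C\big(\mathcal S+\|g\|_\varphi^2\big).$$
To estimate $g$, note that
$$|g|\lesssim|b_s|+|r_s|+p^2+\delta(\mu+|\varepsilon|+|\varepsilon_y|)+|\alpha y\varepsilon_y|.$$
The inequality $\alpha^2y^2\le|\alpha|+\alpha^4y^6$ gives $\|\alpha y\varepsilon_y\|_\varphi^2\lesssim\delta\mathcal N+C_A\delta^2\alpha^4$. Since $\int\varphi_A$ does not depend on $A$, Lemma 2.2 yields $\|g\|_\varphi^2\lesssim\mathcal S+p^4+\theta^9\mathcal N$. Finally, $|\alpha|\mathcal I\lesssim\delta\mathcal N$. ∎

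Next let $\Omega=\varepsilon_{yy}+w^5$ and
$$F=(\alpha+b)\Lambda Q+\beta Q'-(5Q^4\varepsilon+N-w^5)_y.$$
Then (2.7) gives
$$w_s=-\Omega_y+(1+\beta)w_y+\alpha\Lambda w+F_0,\qquad\varepsilon_{ys}=-\Omega_{yy}+(1+\beta)\varepsilon_{yy}+\alpha(\Lambda\varepsilon)_y+F_1,\tag{4.1}$$
where
$$F_0=F-V_y,\qquad F_1=F_y+\beta V_{yy}+\alpha(\Lambda V)_y-b_sP'-r_sS'.$$
Because $N-w^5=10Q^3w^2+10Q^2w^3+5Qw^4$,
$$|F|\lesssim e^{-\frac34|y|}(\mu+p^2+|\varepsilon|+|\varepsilon_y|),\qquad|F_1|\lesssim e^{-\frac34|y|}(\mu+p^2+|\varepsilon|+|\varepsilon_y|+|\varepsilon_{yy}|+\varepsilon_y^2).\tag{4.2}$$

For a weight $\chi$, put $\mathcal H_\chi=\int\chi(\varepsilon_y^2-\frac13w^6)$. In its derivative, the terms containing $\Omega$ add up to $2\int\chi'\varepsilon_y\Omega_y-\int\chi'\Omega^2$. One more integration by parts gives
$$\begin{aligned}\nabla_s\mathcal H_\chi={}&-\int\big(3\chi'\varepsilon_{yy}^2-\chi'''\varepsilon_y^2+\chi'w^{10}\big)-\int(4\chi'\varepsilon_{yy}+2\chi''\varepsilon_y)w^5\\&-\int(1+\beta+\alpha y)\chi'\big(\varepsilon_y^2-\tfrac13w^6\big)+2\int\chi(\varepsilon_yF_1-w^5F_0).\end{aligned}\tag{4.3}$$
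Here and below, the terms with $y\partial_y$ need no decay of the solution. To justify them, write the integral in the variable $x$ before differentiating in time.

**Lemma 4.2 (energy estimates).** *For the weights $\chi=\psi_A$ and $\chi=1$,*
$$\nabla_s\mathcal H_{\psi_A}+c\,\mathcal S\le C\theta^3(\mathcal N+p^4),\qquad\nabla_s\mathcal H_1\le C\theta^{-3}(\mathcal N+p^4).$$

*Proof.* By Sobolev's inequality and (2.2),
$$\int e^{-|y|}\varepsilon_y^4\le\|\varepsilon_y\|^2\sup\big(e^{-|y|}\varepsilon_y^2\big)\lesssim\theta^{-3}\mathcal N.$$
Hence (4.2) and (2.8) give
$$\int e^{|y|/2}F_1^2\lesssim\theta^{-3}\mathcal N+p^4.\tag{4.4}$$
Since $|w|^5\lesssim\delta^2(p^3+|\varepsilon|^3)$, we also have
$$\int|w^5F_0|\lesssim\delta^2(p^4+n^2+\mu^2)\lesssim\theta^3(\mathcal N+p^4).$$
The bound for $\chi=1$ follows from $\int|\varepsilon_yF_1|\le n\,(\int e^{|y|/2}F_1^2)^{1/2}$.

For $\chi=\psi_A$ we have $\psi_A^2/\psi_A'\lesssim e^{(y-A)/2}\le\theta^6e^{|y|/2}$. By (4.4),
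$$\int\psi_A|\varepsilon_yF_1|\lesssim\mathcal S^{1/2}\big(\theta^3(\mathcal N+p^4)\big)^{1/2}.$$
Next use $|\alpha y|\le\frac18+8^3\alpha^4y^4$. The second summand contributes at most $C_A\delta^2\alpha^4$ to (4.3), which is acceptable by (2.8). By Young's inequality and the bounds on $\psi''$ and $\psi'''$, the remaining terms total at most
$$-\tfrac14\mathcal S+C\int\psi_A'w^6.$$
Finally, $\int\psi_A'w^6\lesssim\delta^2(p^4+\mathcal S)$ by (2.3). ∎

**Lemma 4.3 (mass flux).** *Fix a smooth $\omega$ with $\omega=\operatorname{sign}y$ for $|y|\ge1$. Then $\mathcal M=\int\omega w^2$ satisfies $|\mathcal M|\lesssim\delta^2$ and*
$$\mathcal M_s+c\,p^2\le C_An^2.\tag{4.5}$$

*Proof.* By (4.1), $w_s=\varepsilon_y-\varepsilon_{yyy}-(w^5)_y+\beta w_y+\alpha\Lambda w+F$. Since $\varepsilon+V\to0$ at $\pm\infty$,
$$2\int\omega w\varepsilon_y=\Big[\omega(2V\varepsilon+\varepsilon^2)\Big]_{-\infty}^{+\infty}-\int\big(2(\omega V)_y\varepsilon+\omega'\varepsilon^2\big)=-r^2-(r+2mb)^2+O(pn+n^2).$$
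The other contributions are
$$-2\int\omega w\varepsilon_{yyy}=\int\big(\omega'''\varepsilon^2-3\omega'\varepsilon_y^2-2(\omega V)_{yy}\varepsilon_y\big)=O(pn+n^2),$$
$$\int\omega'\big(\tfrac53w^6-(\beta+\alpha y)w^2\big)=O\big(\delta(p^2+n^2)\big),\qquad2\int\omega wF=O\big((p+n)(\mu+p^2+n)\big).$$
Now use $\mu\le C_An+Cp^2$ and $r^2+(r+2mb)^2\gtrsim p^2$. ∎

**Proposition 4.4.** *One can fix $A$ so that, for all small $\delta$, there is a continuous functional $\mathcal G$ on $\mathcal T_\delta$ with the following properties along every $H^1$ solution in $\mathcal T_\delta$:*
$$\mathcal G\approx\|\varepsilon_y\|^2+\lambda^2|E|,\qquad n^2\lesssim\mathcal G,\qquad|b-\rho|\lesssim p^2+\mathcal G,\qquad|\alpha+b|+|\beta|\lesssim n+p^2,\tag{4.6}$$
$$\nabla_s(\rho^3-\mathcal G)\ge\tfrac9{20}\rho^4+c(p^4+n^2),\qquad\nabla_s(\rho^3+\mathcal G)\le\tfrac{11}{20}\rho^4.\tag{4.7}$$
*The constants here depend on $A$ but not on $\delta$. Inequalities (4.5) and (4.7) hold in the sense of distributions.*

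*Proof.* In the proof we keep the earlier convention on constants. Define
$$\mathcal G_0=\theta^{-1}\mathcal H_{\psi_A}+\theta\,\mathcal I+\theta^5\mathcal H_1+\lambda^2|E|,\qquad\mathcal G=e^{\mathcal M}\mathcal G_0.$$
By (2.4), $\int w^6\le C_A\delta^4\|\varepsilon_y\|^2$. This gives the first relation in (4.6). The others follow from (2.2), (2.3), (2.5) and (2.8).

Lemmas 4.1 and 4.2 give, for small $\theta$,
$$\nabla_s\mathcal G_0+c(\theta^{-1}\mathcal S+\theta\mathcal N)\le C\theta p^4.$$
Set $\mathcal D=\theta^{-1}\mathcal S+\theta\mathcal N+p^2\mathcal G$. Since $n^2\mathcal G\le C_A\delta\mathcal N$, Lemma 4.3 yields $\nabla_s\mathcal G+c\mathcal D\le C\theta p^4$.

We have $p^4\lesssim\rho^4+p^3|b-\rho|$, and
$$p^3|b-\rho|\le C_A\delta(p^4+p^2\mathcal G).\tag{4.8}$$
Hence $p^4\lesssim\rho^4+\mathcal D$, and therefore
$$\nabla_s\mathcal G+c\,\mathcal D\le C\theta\rho^4.\tag{4.9}$$

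On the other hand,
$$\nabla_s(\rho^3)=\tfrac12\rho^4+3\rho^2\big(\rho_s-\tfrac\alpha2\rho\big)+\tfrac12\rho^3\big((b-\rho)-(\alpha+b)\big).$$
By (2.9), $|\rho_s-\frac\alpha2\rho|^2\lesssim\theta(\mathcal D+\rho^4)$. The last term is controlled by (4.8), the bound $|\rho|^3\mu\lesssim\delta(\rho^4+\mu^2)$, and (2.8). Thus
$$\big|\nabla_s(\rho^3)-\tfrac12\rho^4\big|\le C\theta^{1/2}(\mathcal D+\rho^4).\tag{4.10}$$
Fix $A$ large. Since $p^4+n^2\le C_A(\mathcal D+\rho^4)$, inequalities (4.9) and (4.10) imply (4.7).

This proves the result for $H^\infty$ solutions. The quantities $\lambda,\rho,p,n,\mathcal M,\mathcal G$ are continuous in $H^1$. By (F1), the time-integrated forms of (4.5) and (4.7) pass to $H^1$ solutions. ∎

From now on $A$ is fixed, $\delta$ is a sufficiently small universal constant, and $\kappa$ is given by (F2) for $\delta/2$. In particular, $\mathcal T_\delta$ and $-\mathcal T_\delta$ are disjoint, and $\frac12\|Q'\|^2\le\lambda^2\|u_x\|^2\le2\|Q'\|^2$ on $\mathcal T_\delta$. Constants may now depend on the solution, except those inherited from Sections 2–4.

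## 5. The two regimes

Let $Z_\pm=(\rho^3\pm\mathcal G)/\lambda^2$. By (4.7), $Z_-$ is nondecreasing. Define the open set
$$\mathcal W=\big\{u\in\mathcal B\cap\mathcal T_\delta:\ \rho^3>\mathcal G,\ \ \lambda^2E<\tfrac\kappa2\|Q'\|^2\big\}.$$
Integrals in $s$ without an upper limit extend to the end of the lifespan.

**Proposition 5.1.** *Suppose $u(t_1)\in\mathcal W$. Then $T<\infty$, $u(t)\in\mathcal W$ on $[t_1,T)$, and $\sigma$ has a finite limit $\sigma^*$. There is $r_*<0$ such that*
$$\rho\sim\frac{|r_*|}m\lambda^{1/2},\qquad\lambda^{5/2}\sim\frac{5|r_*|}{2m}(T-t),\qquad\sigma^*-\sigma\sim\frac{2m}{|r_*|}\lambda^{1/2}.\tag{5.1}$$
*With $X(t)=\sigma+\lambda^{9/10}$, the norm $\|u(t)\|_{H^1(X(t),\infty)}$ is bounded and $u(t,X(t))\to r_*$.*

*Proof.* **Step 1: trapping.** While $u$ stays in $\mathcal T_\delta$, we have $Z_->0$, that is, $\mathcal G<\rho^3$. By (4.6),
$$p\approx\rho>0,\qquad n+\|\varepsilon_y\|\lesssim\rho^{3/2},\qquad\alpha=-\rho\big(1+O(\rho^{1/2})\big),\tag{5.2}$$
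with universal constants. Thus $\lambda$ decreases, and $\lambda^2E<\frac\kappa2\|Q'\|^2$ persists. Consequently $E\le\kappa\|u_x\|^2$, and (F2) places $u$ in $\mathcal T_{\delta/2}$. By continuity, $u$ stays in $\mathcal W$ until time $T$.

**Step 2: a rough rate.** By (4.7) and (5.2),
$$(Z_-)_s\ge\tfrac9{20}\rho Z_-\ge-\tfrac25\alpha Z_-,\qquad(Z_+)_s\le\tfrac{11}{20}\rho Z_+\le-\tfrac35\alpha Z_+.$$
So $\lambda^{2/5}Z_-$ is nondecreasing and $\lambda^{3/5}Z_+$ is nonincreasing. As $Z_-\le\rho^3/\lambda^2\le Z_+$,
$$\lambda^{8/15}\lesssim\rho\lesssim\lambda^{7/15}.\tag{5.3}$$
Now $-\lambda_t=-\alpha\lambda^{-2}\gtrsim1$. Hence $T<\infty$, and $\lambda\to0$ by (F1). Using $ds\approx|d\lambda|/(\lambda\rho)$, we obtain
$$\int_s\lambda\,ds'\lesssim\lambda(s)^{7/15},\qquad\int\rho^2\,ds<\infty,\qquad\int\frac{\rho^6}{\lambda^2}\,ds\lesssim\int_0^{\lambda(t_1)}\lambda^{-2/3}\,d\lambda<\infty.\tag{5.4}$$
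The first bound shows that $\sigma^*<\infty$.

**Step 3: the energy ahead of the soliton.** Work near $T$ and put $Y=\lambda^{-1/10}$. By (5.3),
$$Y\rho\to0,\qquad Y_s\to0,\qquad e^{-Y/2}\lesssim\rho^6\lesssim\lambda^2.$$
Let $\widetilde{\mathcal H}=\int\psi_Y(v_y^2-\frac13v^6)$. By (2.6), $\nabla_s\widetilde{\mathcal H}$ is given by (4.3) with $\chi=\psi_Y$, with $\varepsilon$ and $w$ replaced by $v$, with $F_0=F_1=0$, and with $\beta$ replaced by $\beta+Y_s$.

Where $|\alpha y|>1/8$ we have $|y|\ge2Y$, so the term with $\alpha y$ contributes $O(e^{-c/\rho})$ there. Also, $|v|\lesssim Q+\rho+\langle y\rangle^{1/2}\rho^{3/2}$ gives $\int\psi_Y'v^6\lesssim\rho^6$. Since $v$ is bounded, Young's inequality yields
$$\nabla_s\widetilde{\mathcal H}+\tfrac14\int\psi_Y'v_y^2\le C\int\psi_Y'v^6+Ce^{-c/\rho}\lesssim\rho^6.$$
For $H^1$ solutions, the first inequality follows in integrated form by approximating $u$ while keeping the functions $\lambda,\sigma$ fixed.

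Since $\psi_Y$ is increasing,
$$\psi_Y^{1/2}(y)\,w(y)^2\le2\int_y^\infty\psi_Y^{1/2}|ww_y|.$$
Hence $\int\psi_Yw^6\le4\|w\|^4\int\psi_Yw_y^2$, and so $\widetilde{\mathcal H}\ge\frac12\int\psi_Yv_y^2-Ce^{-Y/2}$. Integrating in $s$ and using (5.4), we find
$$\sup_s\ \lambda^{-2}\!\int\psi_Yv_y^2\ +\ \int\lambda^{-2}\Big(\int\psi_Y'v_y^2\Big)ds<\infty.\tag{5.5}$$
In particular, $u(t)$ is bounded in $H^1(X(t),\infty)$.

**Step 4: the exact rate.** Let $\tilde r=(v,\zeta_Y)$. By (2.3) and (5.2),
$$|\tilde r-r|\lesssim e^{-Y/2}+Y^{1/2}\rho^{3/2}=o(\rho).$$
By (2.6),
$$\tilde r_s-\tfrac\alpha2\tilde r=\big(v_y,\ -\zeta_Y''+(1+\beta+Y_s+\alpha y-5v^4)\zeta_Y\big)=O\Big(\Big(\int\psi_Y'v_y^2\Big)^{1/2}\Big).$$
The left side equals $\lambda^{1/2}(\lambda^{-1/2}\tilde r)_s$. By Cauchy–Schwarz, (5.4) and (5.5), $\lambda^{-1/2}\tilde r$ has a limit $r_*\le0$, and
$$|\lambda^{-1/2}\tilde r-r_*|\lesssim\Big(\int_s\lambda\,ds'\Big)^{1/2}\lesssim\lambda^{7/30}.$$
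If $r_*$ were zero, we would have $\rho\lesssim\lambda^{11/15}$, contradicting (5.3). So $r_*<0$, and $\alpha\lambda^{-1/2}\to r_*/m$. Now (5.1) follows from
$$(\lambda^{5/2})_t=\tfrac52\alpha\lambda^{-1/2},\qquad\frac{d\lambda^{1/2}}{d\sigma}=\frac{\alpha\lambda^{-1/2}}{2(1+\beta)}.$$
Finally, $\lambda^{-1/2}\tilde r$ is an average of $u(t)$ over $[X,X+\lambda]$. By (5.5), $u(t,X(t))\to r_*$. ∎

**Proposition 5.2.** *Let $T\le\infty$. Suppose that on $[t_0,T)$ we have $u(t)\in\mathcal T_\delta$, $\rho^3\le\mathcal G$, and $\lambda$ bounded. Then*
$$\|\varepsilon_y\|\lesssim\lambda,\qquad p\lesssim\lambda^{2/3},\qquad\int(p^2+n^2)\,ds<\infty.$$
*If $T<\infty$, then $\lambda=o((T-t)^{3/7})$.*

*Proof.* The function $Z_-$ is nondecreasing and nonpositive, hence bounded. The first inequality in (4.7) gives
$$\int(p^4+n^2)\lambda^{-2}\,ds<\infty.\tag{5.6}$$
The second then shows that $Z_+$ is bounded above. Therefore $\mathcal G+|\rho|^3\lesssim\lambda^2$, and (4.6) gives the first two bounds. By (5.6), $\int n^2\,ds<\infty$, and (4.5) gives $\int p^2\,ds<\infty$.

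Since $\alpha=\lambda^2\lambda_t$ and $\alpha^4\lesssim p^4+n^2$,
$$\int_{t_0}^T\big|(\lambda^{7/4})_t\big|^4\,dt=\big(\tfrac74\big)^4\int\alpha^4\lambda^{-2}\,ds<\infty.$$
If $T<\infty$, then $\lambda\to0$. Hölder's inequality on $[t,T)$ gives $\lambda(t)^{7/4}=o((T-t)^{3/4})$. ∎

## 6. Proofs of Theorems 1 and 2

### The rates

Let $u_0\in\mathcal B$ and $T<\infty$. By (F1), (F2) and continuity, after a possible change of sign, $u(t)\in\mathcal T_\delta$ on some $[t_0,T)$ and $\lambda\to0$. We may assume $\lambda^2E<\frac\kappa2\|Q'\|^2$ on this interval.

Either $u$ enters $\mathcal W$ and Proposition 5.1 applies, or Proposition 5.2 applies. These give the mutually exclusive rates in (I) and (II). In both cases $\sigma$ is increasing and
$$p\to0,\qquad\|\varepsilon_y\|^2\lesssim\lambda^2+p^3,\qquad\int(p^2+n^2+\alpha^2)\,ds<\infty.\tag{6.1}$$
In particular $\|w_y\|\to0$, so $\lambda\|u_x\|\to\|Q'\|$.

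### Convergence of the remainder

Let $\tilde u(t,x)=\lambda^{-1/2}w((x-\sigma)/\lambda)$. Let $z$ be a Schwartz solution of $z_t+z_{xxx}=0$ with $\|z\|=1$, and put $\mathsf z(s,y)=\lambda^{1/2}z(t,\lambda y+\sigma)$. Using $|\alpha y|\le\frac18+2\alpha^2y^2$,
$$\frac d{ds}\int\psi\,\mathsf z^2=-3\int\psi'\mathsf z_y^2-\int\big((1+\beta+\alpha y)\psi'-\psi'''\big)\mathsf z^2\le-\tfrac12k^2+C\alpha^2,$$
where $k^2=\int\psi'(\mathsf z^2+\mathsf z_y^2)$. Thus $\int k^2\,ds\le C$, independently of $z$.

By (2.6),
$$\frac d{ds}(\tilde u,z)=(v^5-Q^5-w^5,\mathsf z_y)+(\alpha\Lambda Q+\beta Q',\mathsf z)-((w^5)_y,\mathsf z).$$
The first two terms are $O((p+n)k)$. By (2.4) and (6.1), the last is bounded by
$$C\|\varepsilon_y\|^2(\|\varepsilon_y\|+p)\lesssim\lambda^3+p^3,$$
which is integrable in $s$. Hence $(\tilde u(t),z(t))$ is Cauchy as $t\uparrow T$, uniformly in $z$. This means that $e^{t\partial_x^3}\tilde u(t)$ converges in $L^2$. So $\tilde u(t)$ converges in $L^2$ to some $u^*$.

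### The residue in case (II)

The function $\lambda^{-1/2}\varepsilon((x-\sigma)/\lambda)$ has its derivative bounded in $L^2$. It differs from $\tilde u$ by $O(\lambda^{-1/2}p)=O(\lambda^{1/6})$ uniformly. Hence $u^*\in H^1$, and the convergence is locally uniform. The same function vanishes at a point within $O(\lambda)$ of $\sigma(t)$. Therefore $u^*(\sigma^*)=0$ if $\sigma^*<\infty$.

### The residue in case (I)

The last assertion of Proposition 5.1 gives $u^*\in H^1(\sigma^*,\infty)$ and $u^*(\sigma^*+)=r_*$. It remains to prove the discontinuity.

Fix $t$ near $T$, and put $\lambda=\lambda(t)$, $\ell=\lambda^{2/3}$ and $h=\sigma^*-\sigma(t)\approx\lambda^{1/2}$. Choose $0\le\phi\le1$ equal to $1$ on $[\sigma(t)-\ell,\sigma^*+\ell]$, supported in the $\ell$-neighbourhood of this interval, with $|\phi^{(j)}|\lesssim\ell^{-j}$.

By (2.4), (5.1) and (5.2), $\|\tilde u(t')\|_\infty\lesssim\lambda(t')^{-1/8}$. For $t'\ge t$, the same bound holds for $u(t')$ on the support of $\phi'$. Since $\frac d{dt'}\int\phi u=\int(\phi'''u+\phi'u^5)$, and the soliton tends to zero in $L^1$,
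$$\Big|\int\phi u^*-\int\phi u(t)\Big|\lesssim(T-t)\ell^{-5/2}+\int_t^T\lambda(t')^{-5/8}\,dt'\lesssim\lambda^{5/6}=o(h).$$

In $\int\phi u(t)$, the soliton contributes $4m\lambda^{1/2}+o(h)=-2r_*h+o(h)$, by (5.1). On $[X(t),\sigma^*+2\ell]$ we have $\tilde u=r_*+o(1)$, which contributes $r_*h+o(h)$. On the rest of the support, $\tilde u$ contributes $O(\ell\lambda^{-1/8})=o(h)$. Thus
$$h^{-1}\int\phi u^*\to-r_*.$$
If $u^*$ had a representative continuous at $\sigma^*$, this limit would be $r_*$. Since $r_*\ne0$, Theorem 1 is proved. ∎

### Proof of Theorem 2

By the above, $u_0\in\mathcal O$ if and only if $u(t_1)\in\mathcal W\cup(-\mathcal W)$ for some $t_1\in[0,T)$. Since $\mathcal W$ is open, (F1) shows that $\mathcal O$ is open.

Let $\chi\in C_c^\infty$ equal $1$ on $[-1,1]$. For small $b>0$ and $r=O(b)$, put
$$u_0(y)=Q+\chi(b^{3/2}y)(bP+rS).$$
Then $\|u_0-Q\|_{H^1}\lesssim b^{1/4}$ and $E(u_0)=-m^2b-mr+O(b^2)$. By the intermediate value theorem, we can choose $r=-mb+O(b^2)$ so that $E(u_0)=0$.

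The parameters $(1,0,b,r)$ satisfy (2.1) up to exponentially small errors, so the true parameters are exponentially close to them. Hence
$$\mathcal G\approx\|\varepsilon_y\|^2\lesssim b^{7/2},\qquad\rho^3\sim b^3.$$
Thus $u_0\in\mathcal W\subset\mathcal O$ for small $b$. ∎

## 7. Proof of Theorem 3

Fix a nonzero function $\chi\ge0$ in $C_c^\infty(1,2)$. For $R\ge1$, put
$$\Gamma_R(u_0)=R^{-1/4}\int\chi(x/R)\,u_0(x)\,dx.$$
Let $\mathcal R$ be the set of $u_0\in H^1$ for which $R\mapsto\Gamma_R(u_0)$ is unbounded both above and below.

The complement of $\mathcal R$ is the union, over $j\in\mathbb N$ and both signs, of the closed sets $\{\pm\Gamma_R\le j\text{ for all }R\}$. None of these has an interior point. Indeed, if $u_0\in C_c^\infty$, then $u_0\pm R^{-5/8}\chi(\cdot/R)\to u_0$ in $H^1$, while $\pm\Gamma_R$ of this function grows like $R^{1/8}$. By Baire's theorem, $\mathcal R$ is a dense $G_\delta$.

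Suppose that $u_0\in\mathcal B$ violates (a) or (b). We show that $u_0\notin\mathcal R$.

If (a) fails, then $T<\infty$ and $\sigma\to\infty$, and Proposition 5.2 applies after a possible change of sign. If (b) fails, then $E<0$ and $T=\infty$. By (F2) we may assume $u(t)\in\mathcal T_\delta$ for all $t$. Then $\lambda$ is bounded because $\lambda^2|E|\lesssim\delta$, and so $\sigma\to\infty$. By Proposition 5.1 the solution never enters $\mathcal W$, so Proposition 5.2 applies again.

In both cases, on some $[t_0,T)$,
$$\lambda\lesssim1,\qquad\sigma\to\infty,\qquad\int(p^2+n^2)\,ds<\infty.$$

Let $\Theta(y)=\int_{-\infty}^y\Lambda Q$, and put
$$\phi(t,x)=\chi(x/R)\,\Theta\Big(\frac{x-\sigma}\lambda\Big),\qquad J=\int\phi u\,dx.$$
Then $J_t=\int\big((\phi_t+\phi_{xxx})u+\phi_xu^5\big)$. The terms in which a derivative falls on $\chi$ are $O(R^{-1}\lambda^{-3/2})$. In the other terms, replacing $\chi(x/R)$ by $\chi(\sigma/R)$ makes an error of the same size. Therefore
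$$J_s=\lambda^{1/2}\chi(\sigma/R)\,\big(v_{yy}-v+v^5-(\beta+\alpha y)v,\ \Lambda Q\big)+O(\lambda^{3/2}/R).$$
Since $L\Lambda Q=-2Q$ and $(Q,\Lambda Q)=(yQ,\Lambda Q)=0$, the scalar product equals $2(w,Q)+O(p^2+n^2)$. By (2.5), with $E_+=\max(E,0)$,
$$J_s\ge-C\big(E_+\lambda^{5/2}+p^2+n^2+\lambda/R\big).$$

For large $R$, define $t_R$ by $\sigma(t_R)=3R$, and integrate from $t_0$ to $t_R$. On this interval $\int\lambda\,ds\lesssim R$. If $E_+>0$, then $T<\infty$, and
$$\int\lambda^{5/2}\,ds\le\Big(\int\lambda^3\,ds\Big)^{3/4}\Big(\int\lambda\,ds\Big)^{1/4}\lesssim R^{1/4}.$$
Hence $J(t_R)-J(t_0)\ge-CR^{1/4}$ in all cases.

The function $\Theta$ tends exponentially to $0$ at $-\infty$ and to $-2m$ at $+\infty$. Thus $J(t_R)=O(1)$, and
$$J(t_0)=-2m\int\chi(x/R)\,u(t_0)+O(1)=-2m\int\chi(x/R)\,u_0+O(1),$$
where the last step uses (1.1) on $[0,t_0]$. It follows that $\Gamma_R(u_0)$ is bounded below. Since $\mathcal R=-\mathcal R$, the possible change of sign does not matter, and $u_0\notin\mathcal R$. ∎
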